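\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem \ref{thm:main}}
\newtheorem*{thmB}{Theorem \ref{thm:girth}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\maxroot}{\operatorname{maxroot}}

\title{Simple bipartite Ramanujan graphs of all sizes and all degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for all $n\ge d\ge3$ there is a simple $d$-regular bipartite Ramanujan graph with $n$ vertices on each side. Marcus, Spielman and Srivastava obtained all sizes with multiple edges allowed, and Hall, Puder and Sawin obtained simple graphs when $d$ divides $n$. Our tool is the bivariate description of singular values from \cite{G}, in which adding a random block amounts to applying a polynomial in $\partial_x\partial_y$. It lets us insert extra vertices in a random covering without any loss in the spectral bound. We also show that, for every pair of degrees, biregular Ramanujan graphs of any prescribed girth exist in all sufficiently large feasible sizes.
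\end{abstract}

\section{Introduction}

Ramanujan graphs are the graphs whose nontrivial eigenvalues are bounded by the spectral radius of their covering tree. The first infinite families were arithmetic \cite{LPS,Ma,Mo}, and existed only for special degrees and sizes. Interlacing families removed the restriction on the degree in the bipartite case \cite{MSS1}. Finite free convolutions then removed the restriction on the size \cite{MSS4}, but at the price of multiple edges. The goal of this paper is to obtain all degrees and all sizes with simple graphs.

\subsection{An introduction to Ramanujan graphs and coverings}

We write $\lambda_1\ge\lambda_2\ge\dots$ for the eigenvalues of a symmetric matrix, or of the adjacency matrix of a graph.

\begin{defn}[Ramanujan graph]
A bipartite graph is $(c,d)$-biregular if its left vertices have degree $c$ and its right vertices have degree $d$. It is \emph{Ramanujan} if
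\[
\lambda_2\le\rho:=\sqrt{c-1}+\sqrt{d-1}.
\]
For $c=d$ this reads $\lambda_2\le2\sqrt{d-1}$. The spectrum is symmetric, so the bound applies in absolute value to all eigenvalues other than the two extreme ones.
\end{defn}

A simple $d$-regular bipartite graph with $n$ vertices on each side exists exactly when $n\ge d$. The question is whether one of them is always Ramanujan. Two partial answers come from interlacing families.

\begin{thm}[From \cite{MSS4}]
For all $d\ge3$ and all $n$, there is a $d$-regular bipartite Ramanujan multigraph with $n$ vertices on each side.
\end{thm}

\begin{thm}[From \cite{HPS}, and \cite{MSS1} for $q=2$]
For every $q$, a biregular Ramanujan graph has a Ramanujan covering with $q$ sheets.
\end{thm}

Starting from $K_{d,d}$, the second theorem gives simple graphs whenever $d$ divides $n$. Coverings multiply the number of vertices, so they cannot reach a prime $n$ from a smaller graph. Gribinski and Marcus \cite{GM2} extended the first theorem to biregular multigraphs in which one degree divides the other, using the rectangular convolution of \cite{GM1}.

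Two other results deal with general sizes. Alon \cite{A} adds vertices to good expanders and obtains near-Ramanujan graphs. Huang, McKenzie and Yau \cite{HMY} prove that, for fixed $d$, a large random $d$-regular graph is Ramanujan with probability bounded away from zero. Taking bipartite double covers, this answers the question when $nd$ is even and $n$ exceeds a threshold depending on $d$. To our knowledge the question has remained open in general.

We use interlacing families only through the following statement.

\begin{thm}[From {\cite[Section 3]{MSS4}}]\label{thm:interlace}
Let $A_0,\dots,A_m$ be real symmetric matrices of the same size. Let $Q_1,\dots,Q_m$ be independent, each $Q_i$ being a uniformly random permutation matrix of a prescribed set of coordinates, fixing the others. Put $X=A_0+\sum_iQ_iA_iQ_i^T$. Then $p(t)=\E\det(t-X)$ is real-rooted, and $\lambda_1(X)\le\maxroot p$ with positive probability.
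\end{thm}

\subsection{New results and organization of the paper}

\subsubsection{A bivariate operator for each edge}
In \cite{G}, Gribinski encodes singular values by polynomials in the product $xy$, and writes the rectangular convolution as a polynomial in $\partial_x\partial_y$. In Section~\ref{sec:biv} we attach one such operator to each edge of a base graph. These operators only see a determinant with one variable per base vertex. We may therefore replace the deterministic part of our matrix by any graph, or any average of graphs, with the same polynomial. Section~\ref{sec:match} gives the estimates for the matching polynomials that result.

\subsubsection{From coverings to all sizes}
In Section~\ref{sec:insert} we cut some edges of a random covering and attach the loose ends to new vertices. The expected characteristic polynomial becomes an average of matching polynomials, up to one family of cycles whose contribution is small. In Section~\ref{sec:all} we deduce the main result.

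\begin{thmA}
For all $n\ge d\ge3$, there is a simple $d$-regular bipartite Ramanujan graph with $n$ vertices on each side.
\end{thmA}

\subsubsection{Biregular graphs and large girth}
The number of edges of a $(c,d)$-biregular graph is a multiple of $\operatorname{lcm}(c,d)$. In Section~\ref{sec:girth} we show that, for large sizes, this is the only constraint, even if short cycles are forbidden.

\begin{thmB}
Let $c,d\ge2$ and $\Delta=\max(c,d)\ge3$. There is a constant $m_0(c,d)$ such that, for every even $g\ge4$ and every multiple $m$ of $\operatorname{lcm}(c,d)$ with
\[
m\ge m_0(c,d)\,16^{\,g^2\Delta^{g/2}},
\]
there is a simple $(c,d)$-biregular Ramanujan graph with $m$ edges and girth at least $g$.
\end{thmB}

So the girth can be taken to be at least $(2-o(1))\log_\Delta\log m$. The arithmetic graphs have larger girth, but only for special degrees. For general degrees, Paredes \cite{P} obtains near-Ramanujan regular graphs of growing girth. Here the spectral bound is exact.

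\begin{rmk}
Both theorems are existence statements about bipartite graphs. For $c\ne d$ we do not treat the small sizes, and we do not bound the nonzero singular values from below.
\end{rmk}

\section{Bivariate description of a random covering}\label{sec:biv}

Let $B$ be a simple bipartite graph and $q\ge2$, and put $\kappa=q-1$. Over each vertex $a$ of $B$ we place a \emph{fiber} $\{a\}\times\{1,\dots,q\}$. We also allow a finite set of \emph{new vertices}, which belong to no fiber. All matrices act on the real functions on the union of these sets.

Let $\one_a$ be the normalized indicator of the fiber over $a$. Let $V_a$ be the space of functions supported on this fiber with sum zero, and $\Pi_a$ the orthogonal projection onto $V_a$. Let $\Pi_0$ be the projection onto the span of all the $\one_a$.

For an edge $e=ab$, a permutation $\pi_e\in S_q$ defines a perfect matching between the two fibers. Its adjacency matrix is
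\[
\one_a\one_b^T+\one_b\one_a^T+V_e(\pi_e),
\]
where $V_e(\pi_e)$ acts on $V_a\oplus V_b$ with off-diagonal blocks $U,U^T$, and $U$ is the standard representation of $\pi_e$. The covering defined by $\pi=(\pi_e)$ therefore has adjacency matrix $\widehat B+V(\pi)$. Here $\widehat B$ is the adjacency matrix of $B$ written on the vectors $\one_a$, and $V(\pi)=\sum_eV_e(\pi_e)$.

\begin{defn}
For a real symmetric matrix $Y$, and independent uniform permutations $\pi_e$, define
\[
f_Y=\det\Big[t\Big(I-\sum_a\Pi_a\Big)+\sum_at_a\Pi_a-Y\Big],
\qquad
p_Y(t)=\E\det\big[t-Y-V(\pi)\big].
\]
Define also
\[
\D(s)=\sum_{j=0}^{\kappa}(-1)^j\frac{(\kappa-j)!}{\kappa!\,j!}\,s^j .
\]
\end{defn}

We have $\D(\partial_x\partial_y)\{x^\kappa y^\kappa\}=(xy-1)^\kappa$. In the language of \cite{G}, $\D(\partial_x\partial_y)$ is thus the convolution with a square matrix whose singular values all equal $1$.

\begin{prop}\label{prop:operator}
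Writing $\partial_a=\partial/\partial t_a$, we have
\[
p_Y(t)=\prod_{ab\in E(B)}\D(\partial_a\partial_b)\,f_Y\,\Big|_{t_a=t\text{ for all }a}.
\]
Moreover $p_Y$ is real-rooted, and $\lambda_1(Y+V(\pi))\le\maxroot p_Y$ for some $\pi$.
\end{prop}

\begin{proof}
The second assertion is Theorem~\ref{thm:interlace}. Indeed $V_e(\pi_e)$ is the conjugate of $V_e(\mathrm{id})$ by a uniform permutation of one fiber.

For the formula we use the representation-theoretic argument of \cite{HPS}. Fix $e=ab$ and a matrix $T$. Work in an orthonormal basis containing bases of $V_a$ and $V_b$, and expand $\det(T-V_e)$ in the minors of $V_e$. The minor with rows $I_a\cup I_b$ and columns $J_a\cup J_b$ is zero or $\pm\det U[I_a,J_b]\det U[J_a,I_b]$.

The exterior powers $\Lambda^jU$, $0\le j\le\kappa$, are orthogonal, absolutely irreducible and pairwise inequivalent, being the hook representations of $S_q$ \cite{FH}. By Schur orthogonality, the mean of the minor vanishes unless $I_a=J_a$, $I_b=J_b$ and $|I_a|=|I_b|=j$ for some $j$. In that case it equals $(-1)^j/\binom\kappa j$. The sum of the complementary principal minors of $T$ over these $I_a,I_b$ is
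\[
\frac1{j!^2}\,\partial_x^j\partial_y^j\det(T+x\Pi_a+y\Pi_b)\Big|_{x=y=0}.
\]
Hence $\E\det(T-V_e)=\D(\partial_x\partial_y)\det(T+x\Pi_a+y\Pi_b)|_{x=y=0}$. We apply this to each edge in turn.
\end{proof}

\begin{defn}[Matching polynomial]
For a graph $K$ with vertex weights $\omega_v$, put
\[
\mu(K)=\sum_{M\text{ matching of }K}(-1)^{|M|}\prod_{v\text{ not covered by }M}\omega_v .
\]
Subgraphs inherit the weights. If $K$ is a forest with adjacency matrix $A$, then $\mu(K)=\det(\operatorname{diag}\omega-A)$.
\end{defn}

\begin{defn}[Template]
A \emph{template} is a weighted graph $\Gamma$ with $\kappa$ distinguished vertices over each vertex $a$ of $B$, called \emph{sites}. A site over $a$ has weight $t_a$ plus a term free of the variables $t_b$. The weights of the other vertices are free of these variables.
\end{defn}

Throughout, $H$ denotes a uniformly random covering of $B$ with $\kappa$ sheets, drawn on the sites.

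\begin{lemma}\label{lem:template}
For every template $\Gamma$,
\[
\prod_{ab\in E(B)}\D(\partial_a\partial_b)\,\mu(\Gamma)=\E_H\,\mu(\Gamma\cup H).
\]
\end{lemma}

\begin{proof}
Give each site $i$ its own variable $\omega_i$. The polynomial $\mu(\Gamma)$ is affine in each of them, and adding an edge $ij$ applies the operator $1-\partial_{\omega_i}\partial_{\omega_j}$. Averaging over the perfect matchings between the sites over $a$ and over $b$ gives
\[
\sum_j(-1)^j\binom\kappa j^{-1}\sum_{|I|=|J|=j}\partial_I\partial_J,
\]
where $I$ and $J$ are sets of sites over $a$ and $b$. On multiaffine polynomials, $\sum_{|I|=j}\partial_I$ becomes $\partial_a^j/j!$ when the variables over $a$ are identified. The sum is then $\D(\partial_a\partial_b)$.
\end{proof}

\section{Adapting the Heilmann--Lieb bound to weighted vertices}\label{sec:match}

Fix $c,d\ge2$ with $\max(c,d)\ge3$, and put
\[
\alpha=\sqrt{c-1},\qquad\beta=\sqrt{d-1},\qquad w=\frac{\max(\alpha,\beta)}{\alpha\beta-1}.
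\]
For a left vertex $v$ set $(z_v,z_v')=(\beta,\alpha)$, and for a right vertex set $(z_v,z'_v)=(\alpha,\beta)$.

\begin{defn}
A weighted bipartite graph is \emph{admissible} if $\omega_v\ge z_v+(\deg v-1)/z_v'$ for every vertex $v$.
\end{defn}

Subgraphs of an admissible graph are admissible. A graph with left degrees at most $c$, right degrees at most $d$ and all weights at least $\rho$ is admissible. The next lemma is the classical recursion of \cite{HL}.

\begin{lemma}\label{lem:ratio}
Let $K$ be admissible and $U$ an induced subgraph. Then $\mu(U)>0$, and for $v\in U$,
\[
\frac{\mu(U)}{\mu(U-v)}\ge\omega_v-\frac{\deg_Uv}{z_v'}\ge z_v-\frac1{z_v'}\ge\frac1w .
\]
If $v$ has a neighbor in $K$ outside $U$, the ratio is at least $z_v$.
\end{lemma}

\begin{proof}
We induct on $|U|$, using
\[
\mu(U)=\omega_v\,\mu(U-v)-\sum_{u\in U,\ u\sim v}\mu(U-v-u).
\]
Each $u$ in the sum has a neighbor outside $U-v$, so $\mu(U-v)\ge z_u\,\mu(U-v-u)$, and $z_u=z_v'$. This gives the first inequality. The others follow from admissibility.
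\end{proof}

We also use the theorem of Heilmann and Lieb \cite{HL} that $\mu(K)\neq0$ when all weights have positive imaginary part. By Hurwitz's theorem, if some vertices have a common weight $\xi$ and the others have fixed real weights, then $\mu(K)$ is real-rooted in $\xi$ or identically zero.

\begin{cor}[From \cite{HPS}]\label{cor:cover}
If $B$ has left degrees at most $c$ and right degrees at most $d$, then $\lambda_1(V(\pi))\le\rho$ for some $\pi$.
\end{cor}

\begin{proof}
Take $Y=0$. Up to a power of $t$, the polynomial $f_Y$ is that of a template made of isolated sites. So $p_Y$ is a power of $t$ times $\E\mu(H)$, which is positive for $t\ge\rho$. Apply Proposition~\ref{prop:operator}.
\end{proof}

\section{Inserting vertices in a covering}\label{sec:insert}

In this section $c=d\ge3$, and we write $z=\sqrt{d-1}$, so that $\rho=2z$. Put
\begin{equation}\label{eq:sigma}
\sigma=1\quad(d=3),\qquad \sigma=z\quad(4\le d\le7),\qquad\sigma=1.16\,z\quad(d\ge8).
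\end{equation}

\begin{prop}\label{prop:insert}
Let $k\ge d$. Suppose that there is a simple $(k-d+1)$-regular bipartite graph $C$, with $k$ vertices on each side, such that $\lambda_2(C)\le\sigma$. Then for all $1\le r<q$ there is a simple $d$-regular bipartite Ramanujan graph with $qk+r$ vertices on each side.
\end{prop}

\subsection{The construction}

By K\"onig's theorem, $C$ has a perfect matching $a_1b_1,\dots,a_kb_k$, with the $a_i$ on the left. Let $B$ be the bipartite complement of $C$. It is $(d-1)$-regular, it contains no edge $a_ib_i$, and $\lambda_2(B)\le\sigma$. Consequently
\begin{equation}\label{eq:rankone}
\widehat B\preceq\sigma\Pi_0+Z,\qquad\text{with $Z$ positive semidefinite of rank at most one}.
\end{equation}

Take new left vertices $u_1,\dots,u_r$ and new right vertices $v_1,\dots,v_r$. Let $S$ be the adjacency matrix of the forest with the following edges:
\begin{itemize}
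\item $(a_i,j)\sim(b_i,j)$, whenever $i>d$ or $j>r$;
\item $v_j\sim(a_i,j)$ and $u_j\sim(b_i,j)$, whenever $i\le d$ and $j\le r$.
\end{itemize}
For every $\pi$, the matrix $A=S+\widehat B+V(\pi)$ is the adjacency matrix of a simple $d$-regular bipartite graph with $qk+r$ vertices on each side. Put $Y=S+\sigma\Pi_0$. By \eqref{eq:rankone} and Weyl's inequality,
\[
\lambda_2(A)\le\lambda_1(Y+V(\pi)).
\]
By Proposition~\ref{prop:operator}, it suffices to prove that $p_Y(t)>0$ for all $t\ge2z$. We write $y=t-\sigma$, and note that $y>1$ in this range.

\subsection{From the determinant to templates}

We define a random template $\Gamma$ as the disjoint union of two forests. The first is deterministic, and consists of:
\begin{itemize}
\item disjoint edges joining sites over $a_i$ to sites over $b_i$, numbering $q-1$ if $i>d$ and $q-r-1$ if $i\le d$;
\item $r-1$ stars with one leaf at a site over each of $a_1,\dots,a_d$, and $r-1$ stars with one leaf at a site over each of $b_1,\dots,b_d$. Their centers have weight $t$.
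\end{itemize}
This leaves one unused site over each $a\in\{a_1,b_1,\dots,a_d,b_d\}$.

The second forest has two vertices $u,v$ of weight $t$, and two vertices $m_a,o_a$ for each such $a$. Its edges are $vm_{a_i}$, $um_{b_i}$ and $o_{a_i}o_{b_i}$, for $i\le d$. Independently for each $a$, with probability $1-r/q$ the vertex $m_a$ is the remaining site and $o_a$ is an \emph{inert} vertex of weight $y$. With probability $r/q$ the roles are exchanged. All sites over $a$ have weight $t_a$.

For $i<j\le d$, let $\Gamma^{ij}$ be obtained from $\Gamma$ as follows. Delete $u$, $v$ and the four inert vertices over $a_i,b_i,a_j,b_j$. Make the four remaining vertices of the second forest over these points isolated, and lower each of their weights by $y$.

\begin{lemma}\label{lem:det}
We have
\[
f_Y=(y^2-1)^{k-d}\;\E\Big[\mu(\Gamma)-2\Big(\frac rq\Big)^2\Big(1-\frac rq\Big)^2\sum_{i<j}\mu(\Gamma^{ij})\Big].
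\]
\end{lemma}

\begin{proof}
For $i>d$, the fibers over $a_i$ and $b_i$ contribute $(y^2-1)(t_{a_i}t_{b_i}-1)^{q-1}$.

In each other fiber, split the indices into $j\le r$ and $j>r$. Split the functions on each part into constants and functions of sum zero, and do the same for the $u_j$ and for the $v_j$. The functions of sum zero give the remaining edges and the stars of the first forest.

What is left is spanned by the normalized indicators $u$, $v$ of the new vertices, and the normalized indicators $m_a$, $o_a$ of the two parts of each fiber. Put $s=\sqrt{r/q}$ and $s'=\sqrt{1-r/q}$. Since $\one_a=s\,m_a+s'o_a$, the block of our matrix on $(m_a,o_a)$ is
\[
N_a=\begin{bmatrix}s^2y+s'^2t_a& ss'(y-t_a)\\ ss'(y-t_a)&s'^2y+s^2t_a\end{bmatrix},\qquad\det N_a=y\,t_a .
\]
The diagonal entries at $u,v$ equal $t$. The other nonzero entries equal $-1$ and lie on the edges of the second forest. The pattern of the matrix is thus a union of $d$ paths
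\[
v,\ m_{a_i},\ o_{a_i},\ o_{b_i},\ m_{b_i},\ u,
\]
and its only cycles are the unions of two such paths.

Expand the determinant over permutations. The sum over involutions depends on $N_a$ only through its determinant and its two diagonal entries, and is affine in this triple. The triple is the mean of the corresponding triples for $\operatorname{diag}(t_a,y)$ and $\operatorname{diag}(y,t_a)$, taken with probabilities $s'^2$ and $s^2$. So the involutions contribute the mean matching polynomial of the second forest.

The cycle formed by paths $i$ and $j$ has length $10$ and two orientations. It contributes
\[
-2(ss')^4\prod_{a\in\{a_i,b_i,a_j,b_j\}}(t_a-y)
\]
times the determinants of the interiors of the other paths. The same averaging applies to these determinants, and gives the term with $\Gamma^{ij}$.
\end{proof}

\subsection{Controlling the cycles}

Fix $t\ge2z$ and an outcome of $(\Gamma,H)$. Put $K=\Gamma\cup H$ and $K^{ij}=\Gamma^{ij}\cup H$, with all $t_a=t$. In $K$ the inert vertices have degree one, and all other vertices have degree $d$ and weight $t$. The four modified sites of $K^{ij}$ have weight $\sigma$.

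\begin{lemma}\label{lem:cycles}
For all $i<j$, we have $\mu(K)>\dfrac{d(d-1)}{16}\,|\mu(K^{ij})|$.
\end{lemma}

\begin{proof}
Put $y_0=\max(y,z)$. Let $\mu_0$ denote the matching polynomial computed with weight $y_0$ on the inert vertices. With these weights $K$ is admissible. Let $R$ be obtained from $K$ by deleting $u$, $v$ and the eight vertices $m_a,o_a$ with $a\in\{a_i,b_i,a_j,b_j\}$. It is also $K^{ij}$ without its four modified sites.

\smallskip\noindent\emph{Step 1: a lower bound for $\mu_0(K)$.}
The ten deleted vertices span two paths with three vertices and two single edges of $\Gamma$. Delete them one component at a time, each vertex after the first of its component being adjacent to an earlier one. By Lemma~\ref{lem:ratio}, four of the successive ratios are at least $z-1/z$, and the other six are at least $z$. At an inert vertex these bounds improve to $y_0-1/z$ and $y_0$, so by a factor of at least $y_0/z$. There are four inert vertices among the ten, whence
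\begin{equation}\label{eq:lower}
\mu_0(K)\ge y_0^4\,(z^2-1)^4z^{-2}\,\mu_0(R).
\end{equation}

\smallskip\noindent\emph{Step 2: an upper bound for $\mu_0(K^{ij})$.}
Let $I$ be a set of modified sites. Consider the subgraph of $K^{ij}$ induced on $R\cup I$, with the edges inside $I$ removed. Give the vertices of $I$ a common weight $\xi$, and call $\phi_I(\xi)$ the resulting value of $\mu_0$.

This polynomial is real-rooted, of degree $|I|$, with leading coefficient $\mu_0(R)$. Its coefficients alternate in sign, because all induced subgraphs of $R$ have $\mu_0>0$. So it has no negative root. The sites in $I$ have degree at most $d-1$, so the graph is admissible for $\xi\ge2z-1/z$. All roots therefore lie in $[0,2z-1/z]$, and
\[
|\phi_I(\sigma)|\le\Lambda^{|I|}\mu_0(R),\qquad\Lambda:=\max(\sigma,\ 2z-1/z-\sigma).
\]
The only possible edges of $K^{ij}$ between modified sites lie over $a_ib_j$ and $a_jb_i$, and they are disjoint. Expanding in these edges gives
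\begin{equation}\label{eq:upper}
|\mu_0(K^{ij})|\le(\Lambda^2+1)^2\,\mu_0(R).
\end{equation}
The same bound holds if any set of vertices of $R$ is deleted on both sides.

\smallskip\noindent\emph{Step 3: from $y_0$ to $y$.}
Put $\tau=y_0/y\ge1$. For an edge $e$ with $\nu(e)$ inert endpoints, let
\[
\gamma_e=\tau^{\nu(e)}-1\le\nu(e)\,\frac{\tau^2-1}2 .
\]
If $G$ is $K$ or $K^{ij}$, and $G$ has $N$ inert vertices, then
\[
\mu(G)=\tau^{-N}\sum_{J}\ \prod_{e\in J}(-\gamma_e)\ \mu_0(G-J).
\]
Here $J$ runs over the matchings made of edges with an inert endpoint, and $G-J$ is $G$ without the vertices covered by $J$.

By Lemma~\ref{lem:ratio}, deleting the two ends of an edge of an admissible graph divides $\mu_0$ by at least $z^2-1$. We have $N=2d$ for $K$ and $N=2d-4$ for $K^{ij}$. In $K^{ij}$, all edges with an inert endpoint lie inside $R$. In both cases
\[
\sum_e\frac{\gamma_e}{z^2-1}\le\theta:=\frac{d\,(\tau^2-1)}{d-2}.
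\]
It follows from this and \eqref{eq:upper} that
\[
\mu(K)\ge\tau^{-2d}(2-e^\theta)\,\mu_0(K),\qquad
|\mu(K^{ij})|\le\tau^{4-2d}e^\theta(\Lambda^2+1)^2\mu_0(R).
\]
In view of \eqref{eq:lower}, it remains to check that
\begin{equation}\label{eq:numeric}
(2-e^\theta)\,y^4(z^2-1)^4z^{-2}>\frac{d(d-1)}{16}\,e^\theta(\Lambda^2+1)^2 .
\end{equation}

\smallskip\noindent\emph{Step 4: the three values of $\sigma$.}
For $d=3$ we have $y\ge2\sqrt2-1>z$, so $\theta=0$, and $\Lambda<1.13$. The left side of \eqref{eq:numeric} exceeds $5$, and the right side is less than $2$.

For $4\le d\le7$ we have $y\ge z$, $\theta=0$ and $\Lambda=z$. Then \eqref{eq:numeric} follows from $16(d-2)^4>d^3$.

For $d\ge8$ we have $z^2\ge7$, $y\ge0.84z$ and $\Lambda=1.16z$. So $\theta\le\frac43(0.84^{-2}-1)<0.557$ and $e^\theta<1.75$. After division by $z^{10}$, the left side is at least
\[
0.25\cdot0.84^4\cdot(6/7)^4>0.06,
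\]
and the right side is at most
\[
\frac{1.75}{16\cdot7}\Big(1+\frac17\Big)\Big(1.16^2+\frac17\Big)^2<0.04 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:insert}]
We have $(r/q)^2(1-r/q)^2\le1/16$. Proposition~\ref{prop:operator} and Lemmas~\ref{lem:template} and~\ref{lem:det} give, for $t\ge2z$,
\[
p_Y(t)\ge(y^2-1)^{k-d}\;\E\Big[\mu(K)-\frac18\sum_{i<j}|\mu(K^{ij})|\Big].
\]
The sum has $d(d-1)/2$ terms, so the right side is positive by Lemma~\ref{lem:cycles}.
\end{proof}

\section{From coverings to all sizes}\label{sec:all}

\begin{thm}\label{thm:main}
For all $n\ge d\ge3$, there is a simple $d$-regular bipartite Ramanujan graph with $n$ vertices on each side.
\end{thm}

\begin{proof}
We induct on $d$. In degrees $0$, $1$ and $2$, the empty graph, a perfect matching and a cycle have $\lambda_2$ at most $0$, $1$ and $2$. So for every $0\le\delta\le d-2$ and every $k\ge\delta+1$, we may assume that there is a simple $(\delta+1)$-regular bipartite graph, with $k$ vertices on each side, satisfying
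\begin{equation}\label{eq:induction}
\lambda_2\le\max(1,2\sqrt\delta).
\end{equation}
Taking the bipartite complement of a regular graph does not change $\lambda_2$. We keep the notation $z=\sqrt{d-1}$.

\smallskip\noindent\emph{Case 1: $d\le n<2d$.}
Take the complement of the graph of degree $n-d<d$ described above.

\smallskip
For $n\ge2d$, put $q=\lfloor n/d\rfloor$, $k=\lfloor n/q\rfloor$ and $r=n-qk$. Then $d\le k<2d$ and $0\le r<q$. If $r=0$, apply Corollary~\ref{cor:cover} to the graph given by Case~1 for $k$. Assume now that $r\ge1$. Then $qk\le n-1\le(q+1)d-2$, so
\[
\delta:=k-d\le\frac{d-2}q .
\]
Let $C$ be a graph of degree $\delta+1$, with $k$ vertices on each side, satisfying \eqref{eq:induction}.

\smallskip\noindent\emph{Case 2: $q\ge3$.}
If $d\le4$ then $\delta=0$ and $\lambda_2(C)\le1$. If $5\le d\le7$ then $\delta\le1$ and $\lambda_2(C)\le2\le z$. If $d\ge8$ then $\lambda_2(C)\le2z/\sqrt3<1.16z$. So $\lambda_2(C)\le\sigma$ for the value in \eqref{eq:sigma}, and Proposition~\ref{prop:insert} applies.

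\smallskip\noindent\emph{Case 3: $q=2$.}
Now $n=2k+1$ and $\lambda_2(C)\le\sigma':=\sqrt{2z^2-2}$. Let $B$ and the edges $a_ib_i$ be as in Section~\ref{sec:insert}, and write $d=2h+\epsilon$ with $\epsilon\in\{0,1\}$.

Let $B'$ be $B$ together with the edges $a_ib_i$ for $i>h$. By Corollary~\ref{cor:cover}, $B'$ has a covering with two sheets such that $\lambda_1(V(\pi))\le2z$. Add a right vertex $v$ joined to both vertices over each of $a_1,\dots,a_h$. Add a left vertex $u$ joined to both vertices over each of $b_1,\dots,b_h$. Join $u$ to $v$ if $\epsilon=1$. The resulting graph is simple and $d$-regular.

The new edges vanish on the spaces $V_a$. So it remains to bound the second eigenvalue on the span of $u$, $v$ and the $\one_a$. There, after subtracting a matrix of rank at most one as in \eqref{eq:rankone}, we may replace $\widehat B$ by $\sigma'\Pi_0$. Put $y=2z-\sigma'$. Taking a Schur complement onto $u,v$, we see that the resulting matrix is at most $2z$ provided that
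\[
y\ge1\qquad\text{and}\qquad(2z-\epsilon)\,y\ge2h=z^2+1-\epsilon .
\]
From $\sqrt{z^2-1}\le z-\frac1{2z}$ we get $y\ge(2-\sqrt2)z+\frac1{\sqrt2\,z}>1$. For $\epsilon=0$, this gives $2zy\ge(4-2\sqrt2)z^2+\sqrt2>z^2+1$. For $\epsilon=1$, using $z\ge\sqrt2$, it gives
\[
(2z-1)y-z^2\ge0.17z^2-0.59z+0.91>0 .\qedhere
\]
\end{proof}

\section{Biregular graphs and large girth}\label{sec:girth}

We return to general $c,d\ge2$ with $\Delta=\max(c,d)\ge3$, and to the constant $w$ of Section~\ref{sec:match}. We first build one graph of large girth whose second eigenvalue is strictly below $\rho$. We then insert vertices in its coverings.

\subsection{Removing short cycles}

\begin{lemma}\label{lem:kill}
Let $G$ be a simple $(c,d)$-biregular graph with $N$ vertices, and let $\mathcal C$ be a family of vertex-disjoint cycles of $G$. There is a covering with two sheets in which every cycle of $\mathcal C$ lifts to one cycle of twice the length, and in which all eigenvalues on $\bigoplus_aV_a$ are at most $\rho-1/(Nw)$.
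\end{lemma}

\begin{proof}
Take $q=2$, so that the permutations are signs on the edges. Fix the signs on each cycle of $\mathcal C$ so that their product is $-1$. Let $Y$ be the signed adjacency matrix of these cycles on the lines $V_a$, and let $B$ be the graph of the remaining edges.

A cycle $Q$ with sign product $-1$ contributes the factor $\mu(Q)+2$ to $f_Y$. Also $\D(s)=1-s$. Hence $p_Y=t^Np$, where
\[
p(t)=\sum_{\mathcal S\subset\mathcal C}2^{|\mathcal S|}\,\mu(G-\mathcal S).
\]
Here all weights equal $t$, and $G-\mathcal S$ is $G$ without the vertices of the cycles in $\mathcal S$.

By Lemma~\ref{lem:ratio}, each term is positive on $[\rho,\infty)$. Its logarithmic derivative at $\rho$ is at most $Nw$, since $\mu'(U)=\sum_v\mu(U-v)$. As $p$ is real-rooted,
\[
\frac1{\rho-\maxroot p}\le\frac{p'(\rho)}{p(\rho)}\le Nw .
\]
Since $\rho-1/(Nw)>0$, Proposition~\ref{prop:operator} concludes the proof.
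\end{proof}

\begin{cor}\label{cor:base}
For every even $g\ge4$ there is a simple $(c,d)$-biregular graph of girth at least $g$, with $E\le cd\,2^{g^2\Delta^{g/2}}$ edges, such that $\lambda_2\le\rho-1/(Ew)$.
\end{cor}

\begin{proof}
We start from the complete bipartite graph, for which $\lambda_2=0$. Suppose that the current graph $G$ has girth $\ell<g$.

A cycle of length $\ell$ through a given vertex is determined by its first $\ell/2+1$ edges, since two different completions would contain a shorter cycle. So each vertex lies on at most $\Delta^{\ell/2+1}$ such cycles. We can therefore colour them with $\ell\Delta^{\ell/2+1}$ colours, so that cycles of the same colour are vertex-disjoint.

In any covering of $G$, a cycle of length $\ell$ projects to a cycle of length $\ell$, and those lying over one colour are vertex-disjoint. Apply Lemma~\ref{lem:kill} once for each colour. The result has girth at least $\ell+2$.

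We reach girth $g$ after at most $g^2\Delta^{g/2}$ doublings. Every intermediate graph has at most $E$ vertices, where $E$ is the final number of edges. This gives the bound on $\lambda_2$.
\end{proof}

\subsection{Inserting vertices over one edge}

\begin{thm}\label{thm:girth}
Let $c,d\ge2$ and $\Delta=\max(c,d)\ge3$, and put $m_0(c,d)=600\,\Delta w^2(cd)^4$. For every even $g\ge4$ and every multiple $m$ of $\operatorname{lcm}(c,d)$ with $m\ge m_0(c,d)\,16^{g^2\Delta^{g/2}}$, there is a simple $(c,d)$-biregular Ramanujan graph with $m$ edges and girth at least $g$.
\end{thm}

\begin{proof}
Let $G$ be the graph of Corollary~\ref{cor:base}, and put $\eta=1/(Ew)$. Write $m=qE+L$ with $0\le L<E$. Both $c$ and $d$ divide $L$. Since $m\ge600\Delta w^2E^4$ and $\Delta w^2>1$, we have $q\ge576\,\Delta w^2E^3>L$. If $L=0$, we use Corollary~\ref{cor:cover}. Assume that $L>0$.

\smallskip\noindent\emph{The graph.}
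Fix an edge $e_0=ab$ of $G$, with $a$ on the left, and let $B=G-e_0$. Call the first $L$ vertices over $a$ and over $b$ \emph{marked}. Join $(a,j)$ to $(b,j)$ for $j>L$. Attach the marked vertices over $a$, in groups of $d$, to new right vertices. Attach those over $b$, in groups of $c$, to new left vertices. Let $S$ be the adjacency matrix of this forest. For every $\pi$, the matrix $A=S+\widehat B+V(\pi)$ defines a simple $(c,d)$-biregular graph with $m$ edges.

A cycle avoiding the new vertices projects to a closed nonbacktracking walk in $G$, so it has length at least $g$. Any other cycle contains a path of positive length between two marked vertices that avoids the new vertices. Its projection is a nonbacktracking walk with both ends in $\{a,b\}$, which neither starts nor ends with $e_0$. This walk is closed, or becomes closed when $e_0$ is appended. So it has length at least $g-1$, and the girth is at least $g$.

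\smallskip\noindent\emph{Separating the constants.}
Let $m_a,o_a$ be the normalized indicators of the marked and unmarked vertices over $a$, and define $m_b,o_b$ likewise. Let $u,v$ be the normalized indicators of the new left and new right vertices. The span $W$ of these six vectors is invariant under $S$.

Let $O$ be the orthogonal map that rotates the plane $(m_a,o_a)$ so as to send $o_a$ to $\one_a$, does the same over $b$, and fixes the orthogonal complement of the two planes. The sine of the angle is $\sqrt{L/q}$, and $\|S\|=\sqrt\Delta$. So $S-OSO^T$ vanishes on $W^\perp$ and has norm at most
\[
\varepsilon:=4\sqrt{\Delta L/q}\le\frac1{6Ew}\le\eta .
\]

The images under $O$ of the marked coordinate vectors lie in $V_a$ and $V_b$. We complete them to orthonormal bases, using the same basis of the functions of sum zero on the unmarked indices over $a$ and over $b$. Then
\[
OSO^T=\one_a\one_b^T+\one_b\one_a^T+S_1 .
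\]
Here $S_1$ is the adjacency matrix, on these bases and the new vertices, of a forest made of the same stars as $S$ and of $q-L-1$ disjoint edges.

Let $\Pi'$ be the projection onto the coordinates of the vertices of these stars. There are at most $3E$ of them. The projection onto $W$ is at most $\Pi_0+\Pi'$. Also $\widehat B+\one_a\one_b^T+\one_b\one_a^T$ is the adjacency matrix of $G$ on the constants. Therefore, for some $Z\succeq0$ of rank at most one,
\[
A\preceq Z+(\rho-\eta+\varepsilon)\Pi_0+Y+V(\pi),\qquad Y:=S_1+\varepsilon\Pi'.
\]
The matrix $Y+V(\pi)$ vanishes on the range of $\Pi_0$. So $\lambda_2(A)\le\rho$ as soon as $\lambda_1(Y+V(\pi))\le\rho$.

\smallskip\noindent\emph{The expected polynomial.}
Up to a power of $t$, the polynomial $f_Y$ is the matching polynomial of a template $\Gamma$. This template is the forest of $S_1$ together with isolated sites over the other vertices of $G$, with the weights of the star vertices lowered by $\varepsilon$.

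For every $H$, the graph $K=\Gamma\cup H$ has left degrees at most $c$ and right degrees at most $d$. Let $\mu_0$ be its matching polynomial with all weights equal to $t\ge\rho$. Summing over the sets $J$ of star vertices and using Lemma~\ref{lem:ratio},
\[
\mu(K)=\sum_J(-\varepsilon)^{|J|}\mu_0(K-J)\ge\big(2-(1+\varepsilon w)^{3E}\big)\mu_0(K)\ge\big(2-e^{1/2}\big)\mu_0(K)>0 .
\]
By Lemma~\ref{lem:template}, $p_Y$ is positive on $[\rho,\infty)$. Proposition~\ref{prop:operator} gives the required $\pi$.
\end{proof}

\begin{thebibliography}{MSS4}

\bibitem[A]{A} N. Alon, Explicit expanders of every degree and size, \emph{Combinatorica} 41 (2021).

\bibitem[FH]{FH} W. Fulton and J. Harris, \emph{Representation Theory: A First Course}, Springer, 1991.

\bibitem[G]{G} A. Gribinski, A theory of singular values for finite free probability, arXiv preprint, 2022.

\bibitem[GM1]{GM1} A. Gribinski and A. W. Marcus, A rectangular additive convolution for polynomials, \emph{Combinatorial Theory} 2 (2022).

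\bibitem[GM2]{GM2} A. Gribinski and A. W. Marcus, Existence and polynomial time construction of biregular, bipartite Ramanujan graphs of all degrees, arXiv preprint, 2021.

\bibitem[HPS]{HPS} C. Hall, D. Puder and W. F. Sawin, Ramanujan coverings of graphs, \emph{Adv. Math.} 323 (2018).

\bibitem[HL]{HL} O. J. Heilmann and E. H. Lieb, Theory of monomer-dimer systems, \emph{Comm. Math. Phys.} 25 (1972).

\bibitem[HMY]{HMY} J. Huang, T. McKenzie and H.-T. Yau, Ramanujan property and edge universality of random regular graphs, arXiv preprint, 2024.

\bibitem[LPS]{LPS} A. Lubotzky, R. Phillips and P. Sarnak, Ramanujan graphs, \emph{Combinatorica} 8 (1988).

\bibitem[MSS1]{MSS1} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families I: Bipartite Ramanujan graphs of all degrees, \emph{Ann. of Math.} 182 (2015).

\bibitem[MSS4]{MSS4} A. W. Marcus, D. A. Spielman and N. Srivastava, Interlacing families IV: Bipartite Ramanujan graphs of all sizes, \emph{SIAM J. Comput.} 47 (2018).

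\bibitem[Ma]{Ma} G. A. Margulis, Explicit group-theoretic constructions of combinatorial schemes and their applications in the construction of expanders and concentrators, \emph{Problemy Peredachi Informatsii} 24 (1988).

\bibitem[Mo]{Mo} M. Morgenstern, Existence and explicit constructions of $q+1$ regular Ramanujan graphs for every prime power $q$, \emph{J. Combin. Theory Ser. B} 62 (1994).

\bibitem[P]{P} P. Paredes, Spectrum preserving short cycle removal on regular graphs, \emph{Proc. STACS}, 2021.

\end{thebibliography}

\end{document}
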